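\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Peb}{\mathrm{Peb}}
\newcommand{\BW}{\mathrm{BW}}
\title{\Large\bf Optimal elimination of white pebbles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much memory can be saved by white pebbles, that is, by guessing, in the pebble game on directed acyclic graphs. A black-white pebbling of a graph of depth $d$, with $s$ pebbles and $T$ moves, can be converted into a black pebbling with $O(s\lg d/\lg\lg d)$ pebbles and $T^{O(\lg s\lg d)}$ moves. Hence the largest ratio between the black and the black-white pebbling numbers of an $n$-vertex graph is $\Theta(\lg n/\lg\lg n)$. Wilber's separation is thus optimal, and so is the size $\exp(\Theta(s\lg s))$ of the graphs in the quadratic separation of Kalyanasundaram and Schnitger.

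We also determine the trade-off between pebbles and time: for $\lg^2T\le\rho\le s\le T^{1/4}$, a conversion that may use $\rho s$ pebbles takes $T^{\Theta(\lg s/\lg\rho)}$ moves in the worst case.

Our simulation regards the given pebbling as a list of configurations and keeps checkpoints along a virtual tree over this list. The checkpoints are minimum cuts, and a sweep gives the tree a large degree at the price of a constant number of cuts per level.
\end{abstract}

\section{Introduction}

The pebble game models the memory used by a straight-line program. It is played on a directed acyclic graph $G$ with a single sink $z$. A \emph{black} pebble, which stands for a computed value, may be placed on an empty vertex whose predecessors all carry pebbles, and may be removed at any time. A \emph{white} pebble, which stands for a guess, may be placed on any empty vertex, and may be removed only when the predecessors of that vertex all carry pebbles. A pebbling starts from the empty graph, places or removes one pebble per move, and ends with a black pebble on $z$ and no other pebble. Let $\BW(G)$ be the least number of pebbles that suffices, and let $\Peb(G)$ be the least number when only black pebbles are allowed. Throughout, $n$ is the number of vertices, the \emph{depth} is the largest number of vertices on a directed path, and $\lg$ is the binary logarithm.

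White pebbles were introduced by Cook and Sethi~\cite{CS76}. There is a simple way to do without them. Given a black-white pebbling with $s$ pebbles and $T$ moves, compute the vertices of its middle configuration one after the other, and recurse on the two halves. This takes $O(s\lg T)$ black pebbles. However, $T$ need not be polynomial in $n$, and counting configurations gives only $\lg T=O(s\lg n)$.

A bound that does not depend on $T$, namely $O(s^2)$, was obtained by Meyer auf der Heide~\cite{Mey81}. It is attained, but only by graphs of size $\exp(\Theta(s\lg s))$~\cite{KS91}. For graphs of size polynomial in $s$ the best separation, due to Wilber~\cite{Wil88}, is by a factor of $\Omega(\lg s/\lg\lg s)$.

We ask for the exact cost of eliminating white pebbles: how many more pebbles are needed, in terms of the size or depth of the graph, and how many more moves.

\subsection{Main results}

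Our main result is a simulation that turns a black-white pebbling with $s\ge2$ pebbles and $T$ moves, on a graph of depth at most $d$ (where $d\ge4$) and arbitrary indegree, into a black pebbling with
\[
O\!\left(s\,\frac{\lg d}{\lg\lg d}\right)\ \text{pebbles}\qquad\text{and}\qquad T^{O(\lg s\,\lg d)}\ \text{moves}
\]
(Theorem~\ref{thm:main}). The number of pebbles matches the known separations. The largest value of $\Peb(G)/\BW(G)$ over graphs with at most $n$ vertices is therefore $\Theta(\lg n/\lg\lg n)$. More precisely, for all sufficiently large $s$ and $d$, the largest value of $\Peb(G)$ over graphs with $\BW(G)\le s$ and depth at most $d$ is
\[
\Theta\!\left(s\cdot\min\left\{s,\ \frac{\lg d}{\lg\lg d}\right\}\right)
\]
(Theorem~\ref{thm:tight}).

We also obtain a trade-off between pebbles and moves. If the black pebbling may use $\rho s$ pebbles, where $\lg^2T\le\rho\le s\le T^{1/4}$, then the number of moves needed in the worst case is $T^{\Theta(\lg s/\lg\rho)}$ (Theorem~\ref{thm:tradeoff}). In particular, there are planar graphs of indegree two that have linear-time black-white pebblings with $s$ pebbles, while every black pebbling with $s\cdot n^{o(1)}$ pebbles takes superpolynomial time. So the running time of our simulation cannot be made polynomial.

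Our simulation shares its use of a virtual tree with the list traversal synopsis of Matias and Porat~\cite{MP03}. They view a computation as a list, lay a virtual tree over it, and store only states along and near one path of the tree. With a tree of degree $r$ the path has $\log_rT$ levels, and the factor $r$ is paid either in memory or in time. It can be paid in time because the $r$ children of a node may be visited from left to right, each being forgotten once it is passed. We lay such a tree over the list of configurations of a black-white pebbling. The obstacle is that here values depend on each other in both directions along the list, so there is no left-to-right order. Our key step is to find a threshold in the topological order with two properties: above it almost all long dependencies run in one direction, and below it the configurations are smaller.

\subsection{Applications}

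A straight-line program of depth $d$ that can be evaluated with $s$ registers by guessing and checking intermediate values can be evaluated without guesses with $O(s\lg d/\lg\lg d)$ registers. Nothing is assumed about the operations or the domain of the values.

In proof complexity, pebbling formulas inherit upper bounds on resolution space from black pebbling, and lower bounds from black-white pebbling~\cite{BN11}. Nordstr\"om~\cite{Nor12} showed that resolution can beat black pebbling by a factor of $\Omega(\lg n/\lg\lg n)$. Our simulation implies that it never does better than that.

\subsection{Related work}

White pebbles save only a constant factor on trees~\cite{LT80,Mey81} and on pyramids~\cite{Kla85}. For general graphs the best published bounds that we know of are the following, which we state as in~\cite{Nor12}. They are used only in Section~\ref{sec:opt}.

\begin{fact}\label{fact:known}
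(a) \cite{Mey81} Every graph satisfies $\Peb(G)=O(\BW(G)^2)$.\\
(b) \cite{Wil88} For every $q$ there is a graph of bounded indegree and size $q^{O(1)}$ with $\BW=O(q)$ and $\Peb=\Omega(q\lg q/\lg\lg q)$.\\
(c) \cite{KS91} For every $q$ there is a graph of bounded indegree and size $\exp(\Theta(q\lg q))$ with $\BW\le3q+1$ and $\Peb\ge q^2$.
\end{fact}

As for time, Lengauer and Tarjan~\cite{LT82} showed that on bit-reversal graphs $S$ black pebbles take $\Theta(n^2/S+n)$ moves, against $\Theta(n^2/S^2+n)$ with both colors. This is a polynomial gap. Our superpolynomial gap uses the standard argument by pebble-free paths~\cite{PTC77,LT82}.

Recursion on middle configurations goes back to Savitch~\cite{Sav70}, and pebbling by nested separators to Lipton and Tarjan~\cite{LiT80}. The basic simulation of Section~\ref{sec:basic} is of this kind, and we do not claim it as new. The connection between black-white pebblings and vertex separators is due to Lengauer~\cite{Len81}. Recomputing the lower part of a graph on demand is a device of Hopcroft, Paul and Valiant~\cite{HPV77}.

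Closest in technique is the theorem of Hatzel et al.~\cite{HJM24} that an undirected graph of pathwidth less than $a$, with no path on $2^b$ vertices, has treedepth $O(ab)$. We borrow from it the idea of measuring progress along a family of disjoint paths. Their proof uses linked path decompositions and a bound on the length of all undirected paths, whereas we have a bound only on directed paths. Moreover, nested separators alone cannot give our bound: on a single path of $d$ vertices they already hold $\Omega(\lg d)$ pebbles. The factor $\lg\lg d$ is gained by discarding checkpoints, in Sections~\ref{sec:sweep} and~\ref{sec:step}.

\subsection{Outline}

Section~\ref{sec:list} sets up the configuration list. Section~\ref{sec:sim} gives the basic simulation and a method of accounting for more general virtual trees. The advanced simulation and its optimality are the subject of Section~\ref{sec:adv}. The trade-off is proved in Section~\ref{sec:trade}, the applications appear in Section~\ref{sec:app}, and Section~\ref{sec:concl} lists what remains open.

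\section{The configuration list and its windows}\label{sec:list}

In this section we unfold a black-white pebbling into a graph laid out along a list, and describe the subproblems into which a pebbling of this graph is divided. Fix a black-white pebbling of $G$ with at most $s$ pebbles and $T\ge2$ moves, and let $G$ have depth at most $d$. All paths are directed, and a path may consist of one vertex.

\subsection{The unfolded graph}

The configurations are indexed by the times $0,\dots,T$. A \emph{copy} of a vertex of $G$ consists of that vertex and a maximal interval of times at which it carries a pebble. The copy is \emph{alive} at these times. Let $B_t$ be the set of copies alive at time $t$; thus $B_0=\emptyset$. The \emph{anchor} $t_x$ of a copy $x$ is its first time if its pebble is black, and its last time if its pebble is white. By the rules of the game, each predecessor of the underlying vertex has a copy in $B_{t_x}$. Draw an edge from each of these copies to $x$, and call the resulting graph $H$.

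Paths of $H$ project to paths of $G$, so $H$ is acyclic. It has the following properties, which are preserved if the order of the times is reversed.
\begin{itemize}
\item[(H1)] Each vertex is alive during an interval, $|B_t|\le s$, and $B_t,B_{t+1}$ differ in one vertex.
\item[(H2)] Each vertex $x$ and all its predecessors lie in $B_{t_x}$.
\item[(H3)] Every path has at most $d$ vertices.
\end{itemize}
Fix a topological numbering $\ell$ of $H$, and call $\ell(x)$ the \emph{level} of $x$.

It suffices to place a black pebble on a copy of $z$ in $H$. Indeed, keep a pebble on a vertex of $G$ exactly when one of its copies has one. This is a legal black play on $G$ with no more pebbles, and after the final clean-up it has at most two moves for each placement in $H$.

\subsection{Windows, flows and cuts}

A \emph{window} is a nonempty interval $J=[a,b]$ of times. A \emph{forward path of $J$} starts in $B_a$ and ends in $B_b$. A \emph{backward path of $J$} starts in $B_b$ and ends in $B_a$. For a set $U$ of vertices, let $f^+(J,U)$ and $f^-(J,U)$ be the largest numbers of vertex-disjoint forward paths and of vertex-disjoint backward paths of $J$ inside $U$. Put
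\[
f=f^++f^-,\qquad g=\max\{f^+,f^-\},\qquad w(J,U)=\max_{t\in J}|B_t\cap U|.
\]
Then $g\le w\le s$. We say that $J$ is \emph{sealed} in $U$ if $g(J,U)=0$.

\begin{claim}\label{cl:flow}
(a) If $W\subseteq J$, then every forward (backward) path of $J$ contains a forward (backward) path of $W$, each of whose vertices is alive at some time of $W$.\\
(b) Adding one time to a window lowers each of $f^+$ and $f^-$ by $0$ or $1$.\\
(c) Some $f^+(W,U)$ vertices, each alive at some time of $W$, meet all forward paths of $W$ inside $U$. The same holds for $f^-$ and backward paths.
\end{claim}

\begin{proof}
By (H2), consecutive vertices of a path are alive at a common time. Hence a path from $B_t$ to $B_{t'}$ meets $B_u$ for every $u$ between $t$ and $t'$. Let $W=[a',b']$. A forward path of $J$ meets $B_{a'}$, and from there on it meets $B_{b'}$. Take a minimal subpath from $B_{a'}$ to $B_{b'}$. If one of its vertices were alive only before $a'$, the subpath would return to $B_{a'}$ after that vertex. If one were alive only after $b'$, the subpath would meet $B_{b'}$ before that vertex. Both contradict minimality. Backward paths are symmetric, and (a) follows.

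By (a), enlarging a window increases neither number. When an end of the window moves by one, (H1) shows that at most one of the disjoint paths loses its endpoint. This gives (b). For (c), take the set given by Menger's theorem and discard the vertices that are not alive in $W$; by (a), the rest still meet all the paths.
\end{proof}

The union of the two sets in (c) is called a \emph{cut} of $W$ in $U$. It has at most $f(W,U)$ vertices, and $W$ is sealed in every subset of $U$ that avoids it. To \emph{grow} a window inside $J$ means to add times of $J$ to it one by one.

\subsection{Tasks and checkpoints}

A \emph{task} $(v,X)$, where $v\notin X$, asks for a black pebble on the \emph{target} $v$, given that the vertices of $X$ carry pebbles that stay in place and are not counted. Its \emph{cone} $F(v,X)$ is the set of vertices $y\ne v$ that have a path to $v$ avoiding $X$. A task with an empty cone is solved by one placement. The \emph{span} of a task is the set of times at which some vertex of its cone is alive.

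A \emph{subtask} of $(v,X)$ is a task $(u,X')$ with $u\in F(v,X)\cup\{v\}$ and $X'\supseteq X$. Note that $F(u,X')\subseteq F(u,X)\subseteq F(v,X)$. A \emph{reduction with overhead $c$} solves $(v,X)$ by solving a sequence of subtasks, the last of which has target $v$. Between subtasks it \emph{holds} the pebbles on some earlier targets and removes all its other pebbles. In each subtask, $X'\setminus X$ is the held set, and it has at most $c$ vertices. When reductions are nested, their overheads add and their numbers of subtasks multiply.

\begin{claim}\label{cl:check}
For every set $C$, a task reduces with overhead $|C|$ to at most $|C|+1$ subtasks whose cones avoid $C$.
\end{claim}

\begin{proof}
Pebble the vertices of $C\cap F(v,X)$ in order of level, holding all of them, and then pebble $v$. The cone of each subtask contains only vertices of $F(v,X)$ that are of smaller level than its target and are not held.
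\end{proof}

We refer to this reduction as \emph{checkpointing} $C$.

\begin{claim}\label{cl:span}
Let $F=F(v,X)$ be nonempty.\\
(a) Every vertex of $F$ starts a path inside $F$ that ends in $B_{t_v}$. The span is a window $[\alpha,\beta]$ containing $t_v$, and no window inside $[\alpha,t_v]$ or inside $[t_v,\beta]$ is sealed in $F$.\\
(b) If the span is covered by windows that are sealed in $F$, then it is covered by at most four of them.
\end{claim}

\begin{proof}
Take a path to $v$ that avoids $X$, and delete $v$. What remains lies in $F$ and ends in $B_{t_v}$, by (H2). The times at which its vertices are alive form an interval containing $t_v$. Starting from vertices alive at $\alpha$ and at $\beta$, we get a forward path of $[\alpha,t_v]$ and a backward path of $[t_v,\beta]$. Now (a) follows from Claim~\ref{cl:flow}(a).

By (a), a sealed window that meets the span contains $\alpha$, $t_v$ or $\beta$. Of those containing $\alpha$ keep one that extends farthest right. Of those containing $\beta$ keep one that extends farthest left. Of those containing $t_v$ keep one that extends farthest in each direction.
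\end{proof}

\section{Simulation on a virtual tree}\label{sec:sim}

We first present a basic simulation, whose virtual tree is balanced and whose checkpoints are whole configurations. We then show how to count pebbles when the checkpoints are only cuts.

\subsection{The basic simulation}\label{sec:basic}

Fix an integer $r\ge2$. Given a task whose span has $\lambda\ge1$ times, select every $(\lfloor\lambda/r\rfloor+1)$-th time of the span. Fewer than $r$ times are selected. Checkpoint the union of the sets $B_t$ over the selected times. The overhead is at most $(r-1)s$, and there are at most $rs$ subtasks. The span of each subtask is empty or an interval that contains no selected time, so it has at most $\lambda/r$ times. Since $B_0$ is empty, the first span has at most $T$ times. Recursing until the cones are empty gives the following.

\begin{theorem}\label{thm:basic}
Let $r\ge2$ and $h=\lfloor\log_rT\rfloor+1$. Then $G$ has a black pebbling with at most $rsh$ pebbles and at most $2(rs)^h$ moves.
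\end{theorem}

\subsection{Sites, refinements and budgets}

A cut may be much smaller than a configuration, but it does not confine a cone to one side. A cone may therefore extend over several nodes of the virtual tree. We show that this costs only a factor of four.

A node of the tree is a \emph{site}, that is, a pair $(J,U)$ of a window and a set of vertices. A task \emph{fits} the site if its cone is contained in $U$ and $J$ is sealed in its cone. Subtasks of a task that fits a site also fit it. A site is \emph{void} if no task that fits it has a span meeting $J$. For example, a site with $|J|=1$ or with $w(J,U)=0$ is void.

A \emph{refinement of cost $c$} of $(J,U)$ is a family of sites with the following property. Every task that fits $(J,U)$ reduces, with overhead at most $c$, to subtasks such that, for each subtask, the part of its span inside $J$ is covered by windows of sites of the family that the subtask fits.

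Let $\Lambda\ge0$ be an integer. A site \emph{has budget $\Lambda$} if it is void, or if it has a refinement of some integer cost $c$, $1\le c\le\Lambda$, all of whose sites have budget $\Lambda-c$. A site that has budget $\Lambda$ has every larger budget, with the same refinements.

The next lemma descends four branches of the tree at a common rate. This dove-tailing is reminiscent of the red pebbles of~\cite{MP03}.

\begin{lemma}\label{lem:dove}
Suppose that a task fits a site of budget $\Lambda$ whose window contains its span. Then the task is solved by a recursion in which every internal node applies one of the refinements that witness the budget, every leaf has an empty cone, and the costs along every branch sum to at most $4\Lambda$. In particular, $4\Lambda+1$ pebbles suffice.
\end{lemma}

\begin{proof}
For a task with a nonempty cone we keep four slots. They contain between one and four sites that the task fits, whose windows meet the span and together cover it. None of these sites is void. Let the site in slot $i$ have budget $\Lambda_i$, witnessed by a refinement of cost $c_i$. For an unused slot put $\Lambda_i=c_i=0$. Define
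\[
M=\max_i(\Lambda_i-c_i),\qquad \Phi=\sum_{i=1}^4\max\{\Lambda_i,M\}.
\]
Initially $\Phi\le4\Lambda$. Choose a used slot $i$ with $\Lambda_i-c_i=M$, and apply its refinement. Clearly $c_i\le\Phi$.

Consider a resulting subtask with a nonempty cone. Its span is covered by the sites in the other slots together with new sites of budget $M$, and it fits all of these. By Claim~\ref{cl:span}(b), at most four of them suffice, and we may assume that each meets the span. Leave the surviving old sites in their slots and put the new ones in the remaining slots.

The value of $M$ does not increase. A surviving site thus contributes no more to $\Phi$ than before. Every other slot contributed at least the old $M$ and now contributes at most that much, and slot $i$ contributed $M+c_i$. Hence $\Phi$ drops by at least $c_i\ge1$, and the lemma follows by induction on $\Phi$.
\end{proof}

\section{The advanced simulation}\label{sec:adv}

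The advanced simulation splits a window into $r$ pieces with an overhead that does not depend on $r$. Section~\ref{sec:sweep} does this when the upper part of the cone has no long backward paths. Section~\ref{sec:step} reduces the general case to that one, and Section~\ref{sec:phase} bounds the total cost along a branch.

\subsection{The sweep}\label{sec:sweep}

Given a threshold $\tau$, possibly $-\infty$, call a vertex \emph{upper} if its level exceeds $\tau$, and \emph{lower} otherwise. The sweep visits the cuts from left to right and holds only seven of them at a time. Lower vertices are recomputed whenever they are needed.

\begin{lemma}\label{lem:sweep}
Let $(v,X)$ be a task with cone $F$. Let $W_1,\dots,W_m$ be windows, none contained in the union of the others, and let $\widehat W_i$ be a window obtained from $W_i$ by adding at most one time. Suppose that for every $i$:
\begin{itemize}
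\item $C_i$ is a set of at most $c$ vertices, each alive at some time of $W_i$, and $W_i$ is sealed in $F\setminus C_i$;
\item no backward path of $\widehat W_i$ consists of upper vertices of $F$.
\end{itemize}
Then the task reduces with overhead $7c$ to at most $(mc+1)(7c+1)$ subtasks, each of which has a lower target or a cone in which all of $W_1,\dots,W_m$ are sealed.
\end{lemma}

\begin{proof}
If $v$ is lower there is nothing to do, so let $v$ be upper. Write $W_i=[a_i,b_i]$, numbered so that $a_1<\dots<a_m$. Since no window is covered by the others, the $b_i$ increase too, and $b_i<a_{i+2}$. Let $\iota(t)$ be the number of indices $i$ with $a_i\le t$. Then
\begin{equation}\label{eq:contain}
\iota(t)<i\ \text{ and }\ \iota(t')\ge i+2\quad\Longrightarrow\quad W_i\subseteq\widehat W_i\subseteq[t,t'].
\end{equation}
Taking $i=\iota(t)+1$ and using Claim~\ref{cl:flow}(a), we get from the second hypothesis that
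\begin{equation}\label{eq:short}
\iota(t')\le\iota(t)+2\quad\text{whenever a path of upper vertices of $F$ leads from $B_{t'}$ to $B_t$.}
\end{equation}

Let $S$ consist of $v$ and the upper vertices of $F\cap\bigcup_iC_i$. The \emph{stage} $\sigma(u)$ of $u\in S$ is the maximum of $\iota(t_y)$, where $y$ ranges over $u$ and the upper vertices of $F(u,X)$. Stages have three properties.
\begin{itemize}
\item[(S1)] If $y\in S\cap F(u,X)$, then $\sigma(y)\le\sigma(u)$. This holds because $F(y,X)\subseteq F(u,X)$.
\item[(S2)] $\sigma(u)-2\le\iota(t_u)\le\sigma(u)$. Indeed, an upper $y\in F(u,X)$ starts a path in $F$ from $B_{t_y}$ to $B_{t_u}$. Levels increase along the path, so \eqref{eq:short} applies.
\item[(S3)] If $y\in F\cap C_i$ is upper, then $i\le\sigma(y)+2$. Indeed, $y$ is alive at $t_y$ and at a time $t'$ with $\iota(t')\ge i$, and \eqref{eq:short} applies to the one-vertex path $y$.
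\end{itemize}

Put $K_j=C_{j-4}\cup\dots\cup C_{j+2}$, where $C_i=\emptyset$ for $i$ out of range. Process $S$ in order of stage, breaking ties by level. By (S1), $v$ comes last. A vertex $u$ of stage $j$ is processed as follows.
\begin{enumerate}
\item Remove the held pebbles that lie outside $K_j$.
\item Pebble and hold, by one subtask each, the lower vertices of $F\cap K_j$ that are not yet held.
\item Pebble and hold $u$, by one subtask.
\end{enumerate}
At the start of each of these subtasks the held set lies in $K_j$. This gives the bounds on the overhead and on the number of subtasks. It remains to examine the cone $F'\subseteq F(u,X)$ of the subtask in step~3.

First, $F'$ avoids $K_j$. The lower vertices of $F\cap K_j$ are held. Let $y\in F(u,X)\cap C_i$ be upper, with $j-4\le i\le j+2$. By (S1) and $\ell(y)<\ell(u)$, it was processed before $u$. For every $j'$ with $\sigma(y)\le j'\le j$, property (S3) gives $j'-4\le i\le j'+2$, that is, $y\in K_{j'}$. So $y$ is still held.

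Let $h=\iota(t_u)$. By (S2) and the previous paragraph, $W_i$ is sealed in $F'$ whenever $|i-h|\le2$. Suppose that $|i-h|\ge3$ and that $W_i$ is not sealed in $F'$. Then $F'$ has a vertex in $B_{a_i}$, and by Claim~\ref{cl:span}(a) it contains a path from $B_{a_i}$ to $B_{t_u}$. Since $\iota(a_i)=i$, \eqref{eq:contain} shows that this path contains a forward path of $W_{h-2}$ if $i\le h-3$, and a backward path of $W_{h+1}$ if $i\ge h+3$. Both are impossible.
\end{proof}

\subsection{Choosing the threshold}\label{sec:step}

Along a forward path the level rises as we move right in the list, and along a backward path it falls. We split the window where the highest forward paths overtake the highest backward paths. On each side a single threshold then leaves only a few paths of one direction above it, and these few can be cut in all the pieces at once.

\begin{lemma}\label{lem:step}
Let $r\ge2$ and $k\ge1$ be integers, and put $\kappa=\lceil k/r\rceil$. Let $g(J,U)\le2k$, and let $J$ be partitioned into at most $r$ windows, called pieces. Call a site $(J',U')$ with $J'\subseteq J$ and $U'\subseteq U$ \emph{good} if one of the following holds:
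\begin{itemize}
\item[(i)] $U'=U$ and $J'$ lies inside a piece;
\item[(ii)] $U'=U$ and $f(J',U)\ge f(J,U)+\kappa$;
\item[(iii)] $w(J',U')\le w(J,U)-\kappa$.
\end{itemize}
The good sites form a refinement of $(J,U)$ of cost $100k$, whose reductions have $(rk)^{O(1)}$ subtasks.
\end{lemma}

\begin{proof}
Let $J=[a,b]$, $p=f^+(J,U)$ and $q=f^-(J,U)$. Define the \emph{excess} of a window $W\subseteq J$ by
\[
e(W)=\max\{f^+(W,U)-p,\ f^-(W,U)-q\}.
\]
Both differences are nonnegative, $e(J)=0$, and adding one time to $W$ lowers $e(W)$ by $0$ or $1$. If $e(W)\le\kappa$, then a cut of $W$ in $U$ has at most $p+q+2\kappa\le6k$ vertices. If $e(W)=\kappa$, then $(W,U)$ satisfies (ii).

Fix $p$ disjoint forward paths and $q$ disjoint backward paths of $J$ inside $U$; the two families may intersect. For such a path $P$ and $t\in J$, let $P(t)$ be its first vertex in $B_t$. If $P$ is forward and $t<t'$, then its prefix up to $P(t')$ meets $B_t$, so $\ell(P(t))\le\ell(P(t'))$. If $P$ is backward, the inequality is reversed. Let $\varphi(t)$ be the $\kappa$-th largest of the levels $\ell(P(t))$ over the forward paths, or $-\infty$ if $p<\kappa$. Define $\psi(t)$ in the same way from the backward paths. Then $\varphi$ is nondecreasing and $\psi$ is nonincreasing. So $J$ is the union of a prefix $L=\{t:\varphi(t)\le\psi(t)\}$ and a suffix $R=\{t:\varphi(t)\ge\psi(t)\}$.

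We show that a task with cone inside $U$ reduces, with overhead $50k$, to $(rk)^{O(1)}$ subtasks, each of which fits good sites whose windows cover $R$. Reversing the order of the times gives the same statement for $L$, and nesting the two reductions proves the lemma.

We may assume that $R=[t_0,b]$ is nonempty. If $e(R)\ge\kappa$, grow $R$ inside $J$ to a window $W$ with $e(W)=\kappa$, and checkpoint a cut of $W$. All the subtasks fit the good site $(W,U)$. So assume that $e(R)<\kappa$.

\emph{The threshold.} Put $\tau=\varphi(t_0)$. Let $U^\uparrow$ and $U^\downarrow$ be the sets of vertices of $U$ of level greater than $\tau$ and less than $\tau$, respectively.

If $\tau\ne-\infty$, then $\kappa$ of the forward paths have $\ell(P(t_0))\ge\tau$. Their suffixes from $P(t_0)$ avoid $U^\downarrow$ and meet $B_t$ for every $t\in R$. Hence
\begin{equation}\label{eq:low}
w(R,U^\downarrow)\le w(J,U)-\kappa\qquad\text{if }\tau\ne-\infty.
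\end{equation}
Since $\psi(t_0)\le\tau$, at most $\kappa-1$ of the backward paths have $\ell(P(t_0))>\tau$. For each of the others, the prefix up to $P(t_0)$ is a backward path of $R$ that avoids $U^\uparrow$. Thus $f^-(W,U^\uparrow)+q-(\kappa-1)\le f^-(W,U)$ for every window $W\subseteq R$, and so
\begin{equation}\label{eq:high}
f^-(W,U^\uparrow)\le2(\kappa-1)\qquad\text{if }W\subseteq R\text{ and }e(W)<\kappa.
\end{equation}

\emph{The windows.} Consider each nonempty intersection $I$ of a piece with $R$. If $e(I)<\kappa$, put $W=\widehat W=I$; then $(W,U)$ satisfies (i). Otherwise grow $I$ inside $R$, let $\widehat W$ be the first window reached whose excess is less than $\kappa$, and let $W$ be the window just before it. Then $e(W)=\kappa$, and $(W,U)$ satisfies (ii). The windows $W$ cover $R$. Take a minimal subcover $W_1,\dots,W_m$, where $m\le r$, and let $C_i$ be a cut of $W_i$ in $U$.

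By \eqref{eq:high} and Claim~\ref{cl:flow}(c), some set $D$ of at most $2r(\kappa-1)<2k$ vertices meets all backward paths of all the $\widehat W_i$ inside $U^\uparrow$.

\emph{The reduction.} Checkpoint the union of $D$ and a cut of $R$ in $U$, with overhead at most $8k$. To each subtask apply Lemma~\ref{lem:sweep} with $c=6k$, with a further overhead of $42k$. If a resulting subtask has a lower target, then $\tau\ne-\infty$, its cone lies in $U^\downarrow$, and $R$ is sealed in its cone. It therefore fits $(R,U^\downarrow)$, which satisfies (iii) by \eqref{eq:low}. Every other resulting subtask fits all the sites $(W_i,U)$.
\end{proof}

\subsection{Bounding the number of pebbles}\label{sec:phase}

The refinements along a branch are grouped into phases. A phase starts at a site that has $k$ disjoint paths in one direction, and it chooses the pieces so as to divide the vertices of these paths evenly. There are at most $kd$ such vertices however long the window is, and this is why $d$ replaces $T$ in the bound. The phase ends when $g$ has doubled or $w$ has dropped by $k/2$. Sites with very small $g$ are treated separately, which keeps the recursion shallow.

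Fix an integer $r\ge2$, and put
\[
N=\lceil\log_r2d\rceil+4r+(4r+1)r,\qquad K=100N,\qquad \theta=\left\lceil\frac{s}{\lceil\lg(T+1)\rceil}\right\rceil.
\]
A site is \emph{heavy} if $g\ge\theta$, and \emph{light} otherwise. Let $\Psi=4w-g$ for a heavy site and $\Psi=4w$ for a light site, and define
\[
\Lambda(J,U)=K\,\Psi(J,U)+8(\theta-1)\lceil\lg|J|\rceil.
\]

\begin{lemma}\label{lem:budget}
Every site $(J,U)$ has budget $\Lambda(J,U)$. This is witnessed by refinements of cost at least $\theta$, whose reductions have $(rs)^{O(1)}$ subtasks.
\end{lemma}

\begin{proof}
We use induction on the positive integer $\Psi+|J|$. Let $(J_0,U_0)$ be a site that is not void. Then $|J_0|\ge2$ and $w_0=w(J_0,U_0)\ge1$.

\emph{Light sites, $\theta=1$.} Here $g(J_0,U_0)=0$. Take a task that fits the site, with target $v$ and span $[\alpha,\beta]$; a task with an empty cone needs no reduction. By Claim~\ref{cl:span}(a), each of $J_0\cap[\alpha,t_v]$ and $J_0\cap[t_v,\beta]$ is empty or has $g\ge1$ in $U_0$. Grow each nonempty one inside $J_0$ until $g=1$, and checkpoint the union of the cuts of the resulting windows. This shows that the sites $(W,U_0)$ with $W\subseteq J_0$ and $g(W,U_0)=1$ form a refinement of cost $4$. For each of them $\Psi$ is smaller by at least $1$, so $\Lambda$ is smaller by at least $K\ge4$.

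\emph{Light sites, $\theta\ge2$.} Split $J_0$ into two halves of at most $\lceil|J_0|/2\rceil$ times. Keep a half as it is if it is light in $U_0$, and otherwise grow it inside $J_0$ until $g=\theta$. Checkpointing the cuts of the two windows gives a refinement of cost $4\theta$. For a light half, $\Psi$ does not increase and $\lceil\lg|J|\rceil$ drops, so $\Lambda$ drops by at least $8(\theta-1)\ge4\theta$. For a window with $g=\theta$, the value of $\Psi$ drops by at least $\theta$, so $\Lambda$ drops by at least $K\theta\ge4\theta$.

\emph{Heavy sites.} Let $k=g(J_0,U_0)$, so that $\theta\le k\le w_0$, and put $\Lambda_1=\Lambda(J_0,U_0)-Kk\ge0$. For the rest of the proof we consider only sites $(J,U)$ with $J\subseteq J_0$ and $U\subseteq U_0$. Call such a site \emph{finished} if $g(J,U)\ge2k$ or $w(J,U)\le w_0-k/2$. In either case
\[
\Psi(J,U)\le4w_0-2k=\Psi(J_0,U_0)-k,
\]
so by induction every finished site has budget $\Lambda_1$.

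Fix $k$ disjoint paths of $J_0$ inside $U_0$, all forward or all backward, and let $Z$ be the set of their vertices. Then $|Z|\le kd$, and $|Z\cap B_t|\ge k$ for all $t\in J_0$. For $J=[a,b]$ let $\nu(J)$ be the number of vertices of $Z$ whose last time lies in $[a,b-1]$. Let $h(J)$ be the least integer $h\ge0$ with $\nu(J)\le r^hk/2$. Neither quantity increases when $J$ shrinks, and $h(J)\le\lceil\log_r2d\rceil$. With $\kappa=\lceil k/r\rceil$, define for an unfinished site
\[
\mu(J,U)=h(J)+\left\lceil\frac{4k-f(J,U)}{\kappa}\right\rceil+(4r+1)\left\lceil\frac{w(J,U)-w_0+k/2}{\kappa}\right\rceil.
\]
The first ceiling lies between $1$ and $4r$, and the second between $1$ and $r$. Hence $1\le\mu\le N$. We prove by induction on $\mu$ that every unfinished site has budget $\Lambda_1+100k\mu$. For $(J_0,U_0)$ itself this is at most $\Lambda(J_0,U_0)$, as required.

Suppose that $h(J)=0$, where $J=[a,b]$. Of the vertices of $Z\cap B_a$, at most $k/2$ are not alive at time $b$. So the set $Y$ of vertices of $Z$ that are alive throughout $J$ has at least $k/2$ elements. Each of them is a forward path of $J$ by itself. A task that fits $(J,U)$ therefore fits $(J,U\setminus Y)$. This site is finished, because $Y\subseteq U_0\cap B_t$ for all $t\in J$. It forms a refinement on its own, to which we assign the cost $k$.

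Suppose that $h(J)\ge1$. Partition $J$ from left to right into pieces, each as long as possible subject to $\nu\le\nu(J)/r$. Every piece but the last contains the last times of more than $\nu(J)/r$ of the vertices counted by $\nu(J)$. So there are at most $r$ pieces. Since the site is unfinished, $g(J,U)<2k$, and Lemma~\ref{lem:step} gives a refinement of cost $100k$. It suffices to check that $\mu$ is smaller at each of its unfinished sites.

Neither $h$ nor $w$ increases, and in cases (i) and (ii) the value of $f$ does not decrease. In case (i), $h$ drops. In case (ii), the first ceiling drops. In case (iii), the last term drops by at least $4r+1$, while the first ceiling grows by less than $4r$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $s\ge2$ and $d\ge4$. If a graph of depth at most $d$ has a black-white pebbling with $s$ pebbles and $T\ge2$ moves, then it has a black pebbling with $O(s\lg d/\lg\lg d)$ pebbles and $T^{O(\lg s\lg d)}$ moves.
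\end{theorem}

\begin{proof}
Let $v$ be a copy of $z$. Since $B_0$ is empty, the task $(v,\emptyset)$ fits the site $([0,T],V(H))$. We have $\Psi\le4s$ and $(\theta-1)\lceil\lg(T+1)\rceil<s$, so by Lemma~\ref{lem:budget} this site has budget $\Lambda=(4K+8)s$. By Lemma~\ref{lem:dove} the task is solved with
\[
4\Lambda+1=O(sN)=O\big(s\,(r^2+\log_rd)\big)
\]
pebbles. The depth of the recursion is at most $4\Lambda/\theta=O(N\lg T)$, every node has $(rs)^{O(1)}$ children, and every leaf makes one placement. The number of moves is therefore $T^{O(N\lg(rs))}$. For $r=\max\{2,\lfloor(\lg d)^{1/3}\rfloor\}$ we have $N=O(\lg d/\lg\lg d)$ and $N\lg(rs)=O(\lg s\lg d)$.
\end{proof}

\subsection{Optimality of the number of pebbles}\label{sec:opt}

By Theorem~\ref{thm:main}, a large ratio $\Peb(G)/\BW(G)=\rho$ requires depth $\exp(\Omega(\rho\lg\rho))$. The depth is at most the size, so with Fact~\ref{fact:known}(b,c) we obtain the following.

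\begin{corollary}\label{cor:ratio}
The maximum of $\Peb(G)/\BW(G)$ over graphs with at most $n$ vertices is $\Theta(\lg n/\lg\lg n)$. The smallest graph with $\BW(G)\le3q+1$ and $\Peb(G)\ge q^2$ has size $\exp(\Theta(q\lg q))$. Both statements hold for graphs of bounded indegree as well as for arbitrary graphs.
\end{corollary}

The bound is in fact tight for every combination of $s$ and $d$ in which it is below $s^2$.

\begin{theorem}\label{thm:tight}
For all sufficiently large $s$ and $d$, the maximum of $\Peb(G)$ over graphs with $\BW(G)\le s$ and depth at most $d$ is $\Theta(s\min\{s,\lg d/\lg\lg d\})$.
\end{theorem}

\begin{proof}
The upper bound is given by Theorem~\ref{thm:main} and Fact~\ref{fact:known}(a). For the lower bound, choose $q=\Theta(\min\{s,\lg d/\lg\lg d\})$ with $2\le q\le s/4$, such that the graph $G_q$ of Fact~\ref{fact:known}(c) has fewer than $d$ vertices. Let $m=\lfloor s/(4q)\rfloor$. Replace every vertex of $G_q$ by a group of $m$ vertices, and every edge by all $m^2$ edges from the one group to the other. Add a new sink whose predecessors are the group of the old sink.

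The new graph has depth at most $d$. Playing each move of $G_q$ on a whole group gives a black-white pebbling with at most $m(3q+1)+1\le s$ pebbles. Given a black pebbling of the new graph, regard a vertex of $G_q$ as pebbled when its whole group is. A group can become full only while the groups of all its predecessors are full, so this is a legal black play, and it reaches the sink of $G_q$. At some moment, therefore, at least $mq^2\ge sq/8$ pebbles are in use.
\end{proof}

\section{A tight trade-off between pebbles and moves}\label{sec:trade}

Theorem~\ref{thm:basic} exchanges pebbles for moves through the degree of the virtual tree. We show that its rate of exchange is optimal up to a constant factor in the exponent. The hard instance is a list that is traversed back and forth, each traversal reading the values of the previous one.

Let $Q(m,L)$ have a vertex $(i,c)$ for each row $1\le i\le m$ and column $1\le c\le L$. There is an edge from $(i-1,c)$ to $(i,c)$. Row $i$ is a path, directed to the right if $m-i$ is even and to the left otherwise. The graph is planar, has indegree at most two, and has the single sink $(m,L)$.

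\begin{claim}\label{cl:snakebw}
$Q(m,L)$ has a black-white pebbling with at most $2m$ pebbles and at most $2mL$ moves.
\end{claim}

\begin{proof}
Use black pebbles in the rows directed to the right and white pebbles in the others. For $c=1,\dots,L$, fill column $c$ in increasing order of rows, and then, if $c>1$, clear column $c-1$ in decreasing order of rows. At the end clear column $L$ in the same way, except for the sink. Whenever a black pebble is placed or a white pebble is removed, the predecessors of its vertex are pebbled.
\end{proof}

\begin{lemma}\label{lem:snake}
Let $\delta,b,h$ be positive integers with $m>4\delta h$ and $L\ge2\delta(2b)^h$. Every black pebbling of $Q(m,L)$ with at most $b\delta$ pebbles has at least $(2\delta)^h$ moves.
\end{lemma}

\begin{proof}
Put $L_j=2\delta(2b)^j$. A \emph{pass of order $j$} is a sequence of consecutive moves during which a pebble is placed on each of $L_j$ consecutive vertices of some row $i>4\delta j$. The whole pebbling is a pass of order $h$. A pass of order $0$ has at least one move. It thus suffices to show that a pass of order $j\ge1$ contains $2\delta$ disjoint passes of order $j-1$.

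Divide the $L_j$ columns of the pass into $b$ blocks of $2L_{j-1}$ columns. When the pass begins, some block contains at most $\delta$ pebbles, over all rows. In this block choose a pebble-free column $c_1$ among the first $\delta+1$, and a pebble-free column $c_2$ among the last $\delta+1$. The interval $[c_1,c_2]$ has at least $2L_{j-1}-2\delta\ge L_{j-1}$ columns. Divide the rows $i-4\delta,\dots,i-1$ into $2\delta$ pairs of adjacent rows. At least $\delta$ of these pairs are pebble-free within the block. They give $2\delta$ rows of alternating directions, all with index greater than $4\delta(j-1)$.

Form a path that runs along the lowest of these rows from one of the columns $c_1,c_2$ to the other, climbs that column to the next chosen row, runs back, and so on, and finally climbs to row $i$. The path is pebble-free when the pass begins, and its last vertex receives a pebble during the pass. Hence all its vertices receive pebbles during the pass, and their first placements occur in the order of the path. Its $2\delta$ horizontal segments give the required disjoint passes.
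\end{proof}

\begin{theorem}\label{thm:tradeoff}
Let $T$ be sufficiently large, and let $\rho$ and $s$ be integers with $\lg^2T\le\rho\le s\le T^{1/4}$. Every graph that has a black-white pebbling with at most $s$ pebbles and $T$ moves has a black pebbling with at most $\rho s$ pebbles and $T^{O(\lg s/\lg\rho)}$ moves. For some such graph, which is planar and has indegree two, every black pebbling with at most $\rho s$ pebbles has at least $T^{\lg s/(24\lg\rho)}$ moves.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:basic} with $r=\lfloor\sqrt\rho\rfloor$. There $h=O(\lg T/\lg\rho)$ and $h\le\lg T\le\sqrt\rho$. So $rsh\le\rho s$ and $2(rs)^h\le s^{2h}$, which gives the upper bound.

For the lower bound put
\[
m=\lfloor s/2\rfloor,\quad L=\lfloor T/s\rfloor,\quad h=\left\lfloor\frac{\lg T}{4\lg\rho}\right\rfloor,\quad \delta=\left\lfloor\frac{s}{10h}\right\rfloor,\quad b=20\rho h.
\]
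By Claim~\ref{cl:snakebw}, $Q(m,L)$ has the required black-white pebbling. We have $1\le h\le\sqrt\rho/4\le\sqrt s/4$. For large $T$ it follows that $\delta\ge s/(20h)$, and hence $b\delta\ge\rho s$ and $2\delta\ge s^{1/3}$. Also $4\delta h\le0.4s<m$ and $2b\le\rho^2$, so $2\delta(2b)^h\le sT^{1/2}/5\le L$. Lemma~\ref{lem:snake} gives at least $s^{h/3}$ moves, and $h\ge\lg T/(8\lg\rho)$.
\end{proof}

The graph in this proof has $n=\Theta(T)$ vertices. Taking $s=\lfloor T^{1/4}\rfloor$, we see that $s\cdot n^{o(1)}$ black pebbles require $n^{\omega(1)}$ moves, and that $s\lg^{O(1)}n$ black pebbles require $n^{\Omega(\lg n/\lg\lg n)}$ moves.

\section{Straight-line programs and resolution}\label{sec:app}

Represent a straight-line program by its dependency graph. An evaluation that may guess a value, provided that it checks the guess against the operands before releasing the register, is a black-white pebbling. An evaluation that only computes, recomputes and erases is a black pebbling. Theorem~\ref{thm:main} thus has the following reading.

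\begin{corollary}
A straight-line program of depth $d\ge4$ that has an evaluation with guesses in $s$ registers has an evaluation without guesses in $O(s\lg d/\lg\lg d)$ registers.
\end{corollary}

For a graph $G$ of bounded indegree, the \emph{pebbling formula} has one variable per vertex. It states that the sources are true, that a vertex is true if all its predecessors are, and that the sink is false. Replace each variable by the exclusive or of two new variables, and expand the result into clauses. Let $\mathrm{Sp}(G)$ be the least number of clauses that a resolution refutation of this formula has to keep in memory at once.

It is known that $\mathrm{Sp}(G)=\Omega(\BW(G))$ and $\mathrm{Sp}(G)=O(\Peb(G))$~\cite{BN11}. Nordstr\"om~\cite{Nor12} gave graphs of size $q^{O(1)}$ with $\mathrm{Sp}(G)=O(q)$ and $\Peb(G)=\Omega(q\lg q/\lg\lg q)$. Together with Corollary~\ref{cor:ratio}, these results determine the worst case.

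\begin{corollary}
Over graphs of bounded indegree with at most $n$ vertices, the maximum of $\Peb(G)/\mathrm{Sp}(G)$ is $\Theta(\lg n/\lg\lg n)$.
\end{corollary}

\section{Conclusions}\label{sec:concl}

Checkpoints on a virtual tree over the configuration list eliminate white pebbles with the optimal number of pebbles, up to a constant factor. When a factor of at least $\lg^2T$ in pebbles is allowed, they also give the optimal number of moves, up to a constant factor in the exponent.

Two finer questions are not answered here. At the optimal number of pebbles, for $\lg^2T\le s\le T^{1/4}$, we know only that the worst-case number of moves lies between $T^{\Omega(\lg s/\lg\lg T)}$ and $T^{O(\lg s\lg T)}$. Also, when $\BW(G)=n^{1-o(1)}$, we do not know whether $n$ can be replaced by $n/\BW(G)$ in the bound on the ratio.

\end{document}
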